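# An $L_1$-in-time estimate for the Ricci flow near gravitational instantons, and their dynamical stability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every gravitational instanton is dynamically stable under the Ricci flow. This covers the Taub–NUT and Atiyah–Hitchin metrics, and all six asymptotic types ALE, ALF, ALG, ALG\*, ALH and ALH\*. The perturbations need not be symmetric or Kähler, and the flow converges with no correction by diffeomorphisms. The proof rests on a time-independent bound for the Ricci tensor in $L_1(0,t;L_\infty)$, obtained from a heat equation for the torsion of a frame of self-dual forms. In the ALE case, perturbations in $L_p$ are allowed for every finite $p$.

## Introduction

We study the Ricci flow
$$\partial_tg=-2\,\mathrm{Ric}(g),\qquad g|_{t=0}=g_0,\tag{1}$$
on a noncompact four-manifold $M$, when $g_0$ is close to a *gravitational instanton* $\bar g$. By this we mean a complete, non-flat hyperkähler metric with square integrable curvature. Such a metric is a steady state of (1), and the question is whether it is stable. We look for an inequality
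$$\int_0^t\|\mathrm{Ric}(g(s))\|_{L_\infty}\,ds\le C\|g_0-\bar g\|_X\tag{2}$$
with $C$ *independent of $t$*. It keeps $g(t)$ close to $\bar g$ and forces it to converge, in the same way as an $L_1$-in-time Lipschitz bound on a velocity field controls its flow map.

The flat case suggests a choice of $X$. Write
$$[h]_{x,R}:=\Big(\frac1{|B(x,R)|}\int_{B(x,R)}|h|^2\Big)^{1/2},\qquad \|h\|_{X^\tau}:=\|h\|_{C^2}+\sup_{x,\;R\ge1}R^\tau[h]_{x,R}.$$
On $\mathbb R^n$, the formula for the heat kernel gives
$$\|\nabla^2e^{t\Delta}h\|_{L_\infty}\le C(1+t)^{-1-\tau/2}\|h\|_{X^\tau},$$
which is integrable in time for any $\tau>0$. The first part of the norm controls the high frequencies and the second part the low ones. On an instanton this computation breaks down, because the linearization of (1) has a kernel in $L_2$.

For the stability of compact Ricci-flat metrics see [12, 22], and for Euclidean space [16, 21]. Deruelle and Kröncke [7] treated linearly stable, integrable ALE spaces and perturbations in $L_2\cap L_\infty$. Kröncke and Petersen [17] reached $L_p\cap L_\infty$ for $p<n$ when there is a parallel spinor; see also [24]. For the Taub–NUT metric, stability was observed numerically in [14] and proved by Di Giovanni [8] in a class of symmetric metrics. Kim and Ozuch [15] developed a variational theory for ALF metrics and showed that the conformally Kähler examples which are not hyperkähler are unstable. To our knowledge, stability under general perturbations was open for every instanton that is not ALE.

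Throughout, initial metrics are smooth and all derivatives of $g_0-\bar g$ are bounded. The Ricci flow is the complete solution with bounded curvature [4, 23].

**Theorem 1.** *Let $(M,\bar g)$ be a gravitational instanton whose volume grows like $R^d$. There is $\tau_*\in[0,d/2)$, with $\tau_*=0$ in the ALE case and $\tau_*=1$ in the ALF case, such that the following holds. For every $\tau>\tau_*$ there are $\varepsilon_0>0$, $\gamma>1$ and $C$ such that, if*
$$\varepsilon:=\|g_0-\bar g\|_{X^\tau}\le\varepsilon_0,$$
*then the solution of (1) exists for all $t\ge0$. It converges in $C^k(M)$, for every $k$, to a gravitational instanton $g_\infty$ with the same volume growth, and*
$$\|\mathrm{Ric}(g(t))\|_{L_\infty}\le C\varepsilon(1+t)^{-\gamma},\qquad\|g(t)-g_\infty\|_{L_\infty}\le C\varepsilon(1+t)^{1-\gamma}.$$

The inequality $\tau_*<d/2$ ensures that small compactly supported perturbations are always allowed.

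The plan of the proof is that of Danchin and Mucha [6] for the heat equation in exterior domains. Local parabolic regularity gives the desired $L_1$-in-time estimate up to a lower order term. That term is then shown to decay at an integrable rate, by comparison with the scalar heat equation and at the cost of a second norm for the low frequencies. In [6] this requires dimension at least three.

Two further ingredients are needed here. First, to avoid the kernel, we apply the scheme to the torsion $T=d\omega$ of a frame $\omega$ of self-dual forms instead of the metric. The torsion vanishes for all hyperkähler structures, it controls the Ricci tensor, and it solves a heat equation in which the large part of the curvature does not appear. This is enough in the ALF case. Second, when $d\le2$, or when the data decay slowly on an ALE space, the lower order term is not integrable in time. We then gain the missing decay from an inequality for the Chern–Simons integral on the cross-sections of the end.

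Several of these tools have precedents. Flows of geometric structures driven by the Ricci tensor and the divergence of the torsion are studied in [10, 11], and a related flow of triples of two-forms in [25]. The use of the Chern–Simons integral to get decay is classical in gauge theory [9].

Section 1 collects the geometric and parabolic tools. Section 2 proves (2). Section 3 deduces Theorem 1 and its versions for weighted and Lebesgue spaces.

## 1. Tools

Balls, volumes and the averages $[\,\cdot\,]_{x,R}$ refer to $\bar g$. We fix $o\in M$ and set $r(x)=1+\operatorname{dist}(o,x)$. The Bishop–Gromov inequality
$$|B(x,\lambda R)|\le\lambda^4|B(x,R)|\qquad(\lambda\ge1)$$
will be used without comment.

### 1.1 The ends of gravitational instantons

By Cheeger and Tian [3],
$$|\mathrm{Rm}(\bar g)|\le Cr^{-2}.\tag{3}$$
By Sun and Zhang [18], $M$ has one end, on which $\bar g$ is asymptotic to one of six models. The ALF models have $d=3$, and we use nothing about them except their volume growth. The other five have the form $ds^2+k_s$ on $(s_0,\infty)\times\Sigma$, with $s\approx r$ and $|\Sigma|_{k_s}\approx s^{d-1}$. They are as follows (see also [5] for ALG\*).

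- **ALE** ($d=4$). $(\Sigma,k_s)$ is a quotient of the round sphere of radius $s$.
- **ALG** ($d=2$) and **ALH** ($d=1$). $(\Sigma,k_s)$ is a closed flat manifold of diameter $O(s)$.
- **ALH\*** ($d=4/3$). Up to scaling, the model is $z(dz^2+g_{\mathbb T^2})+z^{-1}\Theta^2$. Here $\Theta$ is a connection form of constant nonzero curvature on a circle bundle over a flat torus, and $s\approx z^{3/2}$.
- **ALG\*** ($d=2$). Up to scaling, the model is the quotient of $V(d\varrho^2+\varrho^2d\theta_1^2+d\theta_2^2)+V^{-1}\Theta^2$ by a free isometric involution that changes $\Theta$ into $-\Theta$. Here $V=c_1+c_2\log\varrho$ with $c_2>0$, $d\Theta=c_2\,d\theta_1\wedge d\theta_2$, and $s\approx\varrho V^{1/2}$.

In all cases $|B(o,R)|\approx R^d$ for $R\ge1$. For the four unstarred types, $|B(x,R)|\approx R^d$ uniformly in $x$.

**Lemma 1.** *For each type other than ALF there is $\nu\in(0,d]$, with $\nu=4$ in the ALE case, such that for large $s$ and all one-forms $\psi$ on $\Sigma$,*
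$$\Big|\int_\Sigma\psi\wedge d\psi\Big|\le\frac{2s}\nu\,\|d\psi\|^2_{L_2(\Sigma,k_s)}.\tag{4}$$

*Proof.* The integral is unchanged when a closed form is added to $\psi$. It therefore suffices to show that the $L_2$ distance from $\psi$ to the closed forms is at most $(2s/\nu)\|d\psi\|$. We may also pass to a finite cover.

On the sphere of radius $s$, the first eigenvalue of the Hodge Laplacian on coexact one-forms is $4/s^2$. This gives $\nu=4$. A flat three-manifold is covered, with bounded degree, by a flat torus, and Fourier series settle the ALG and ALH cases.

In the starred cases, $\Sigma$ or its double cover is a circle bundle over a flat two-torus. Its metric is $k+\theta^2$, with $d\theta=b\,\mathrm{vol}_k$ and $b$ constant. The fibres and the base have diameter $O(s)$, and $|b|=O(1/s)$. Let $Z$ be the unit vertical field and $\Phi_u$ its flow, which consists of isometries. By Cartan's formula,
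$$\Phi_u^*\psi-\psi=\int_0^u\Phi_v^*(\iota_Zd\psi)\,dv+\text{an exact form}.$$
So $\psi$ differs from its average along the fibres by an exact form and an error of norm $O(s\|d\psi\|)$. Averaging does not increase $\|d\psi\|$ and preserves $\int\psi(Z)$.

We may thus assume $\psi=f\theta+\xi$, with $f$ and $\xi$ defined on the base. Then
$$d\psi=df\wedge\theta+(bf\,\mathrm{vol}_k+d\xi),$$
and the two terms are orthogonal. Let $\bar f$ be the mean of $f$. The Poincaré inequality gives $\|f-\bar f\|\le Cs\|d\psi\|$. Integrating the second term over the base gives $\|b\bar f\|\le\|d\psi\|$. Hence $\|d\xi\|\le C\|d\psi\|$, and $\xi$ is within $Cs\|d\psi\|$ of a closed form.

It remains to bound $\bar f\theta$. In the ALH\* case $|b|\approx1/s$, so $\|\bar f\|\le Cs\|d\psi\|$. In the ALG\* case the involution preserves $\psi$ and reverses $Z$, so $\bar f=0$. ∎

### 1.2 Frames of self-dual forms

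Let $g$ be a metric on the oriented manifold $M$. Let $\mathcal R$ be its curvature operator on two-forms, normalized to be the identity on the unit sphere. Denote by $\mathcal R^+$ its restriction to the bundle $\Lambda^+$ of self-dual forms.

The operator $\mathcal R^+$ has two blocks, $\mathbf A:\Lambda^+\to\Lambda^+$ and $\mathbf B:\Lambda^+\to\Lambda^-$. The trace of $\mathbf A$ is a quarter of the scalar curvature, and $\mathbf B$ represents the traceless Ricci tensor. Hence
$$|\mathrm{Ric}|\le C|\mathcal R^+|.\tag{5}$$

A *frame* is a triple $\omega=(\omega_1,\omega_2,\omega_3)$ of sections of $\Lambda^+$ with $\langle\omega_i,\omega_j\rangle=2\delta_{ij}$. A metric is hyperkähler when it has a parallel frame, and we denote by $\bar\omega$ that of $\bar g$.

For any frame, define one-forms $A_i$ and three-forms $T_i$ by
$$\nabla\omega_i=A_k\otimes\omega_j-A_j\otimes\omega_k,\qquad T_i=d\omega_i,$$
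where $(i,j,k)$ is a cyclic permutation of $(1,2,3)$. The next lemma is standard; compare [13].

**Lemma 2.** *We have $|A|\approx|T|$ and $|\nabla A|\le C(|\nabla T|+|T|^2)$, with universal constants. Moreover,*
$$\mathcal R(\omega_i)=\pm(dA_i+A_j\wedge A_k),\tag{6}$$
*where the sign depends only on the orientation of the frame. Consequently,*
$$|\mathcal R^+|\le C(|dA|+|T|^2)\le C'(|\nabla T|+|T|^2),\qquad|d^+A|\le C(|\mathbf A|+|T|^2),\tag{7}$$
*where $d^+$ is the self-dual part of $d$.*

*Proof.* The maps $J_i\alpha=*(\alpha\wedge\omega_i)$ are anticommuting complex structures on one-forms. With $b_i=J_iA_i$,
$$*T_i=J_jA_k-J_kA_j=-J_jJ_k(b_j+b_k).$$
These three relations can be solved for the $b_i$. So $A$ is a linear function of $T$ whose coefficients are polynomials in the $J_i$. This gives the first two claims.

Differentiating once more, we find that the curvature of $\Lambda^+$ acts by
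$$\omega_i\mapsto F_k\otimes\omega_j-F_j\otimes\omega_k,\qquad F_i=dA_i+A_j\wedge A_k.$$
On a pair of vectors $(X,Y)$, it also acts, up to sign, as the commutator with the self-dual part of $\mathcal R(X\wedge Y)$. That part is $\frac12\sum_i\mathcal R(\omega_i)(X,Y)\,\omega_i$. Since $[J_i,J_j]=\pm2J_k$, we obtain (6). ∎

### 1.3 Parabolic estimates

Along a complete Ricci flow with bounded curvature, the maximum principle applies to bounded subsolutions, and Shi's estimates bound the derivatives of the curvature [23]. We write $\Delta=-\nabla^*\nabla$.

Let $D_t$ be the time derivative in Uhlenbeck's moving frames. It is compatible with the metric and preserves $\Lambda^\pm$. On two-forms,
$$D_t\eta=\partial_t\eta+\mathrm{Ric}\circ\eta,\qquad(\mathrm{Ric}\circ\eta)(X,Y)=\eta(\mathrm{Ric}\,X,Y)+\eta(X,\mathrm{Ric}\,Y).$$
Hamilton's equations for the blocks of the curvature operator [26] have the form
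$$D_t\mathbf A=\Delta\mathbf A+\mathbf A*\mathbf A+\mathbf B*\mathbf B,\qquad D_t\mathcal R^+=\Delta\mathcal R^++\mathrm{Rm}*\mathcal R^+,\tag{8}$$
where $*$ stands for universal bilinear expressions.

**Lemma 3.** *Let $\bar g$ be complete and Ricci-flat. Let $g$ be a Ricci flow on $[t-\varrho^2,t]$ with $\frac12\bar g\le g\le2\bar g$ and $|\mathrm{Ric}|\le K\varrho^{-2}$. If $u\ge0$ and $(\partial_t-\Delta)u\le K\varrho^{-2}u$, then*
$$u(x,t)\le\frac{C_K}{\varrho^2|B(x,\varrho)|}\int_{t-\varrho^2}^t\int_{B(x,\varrho)}u.$$

This is Moser's mean value inequality in the form given by Saloff-Coste [20]. Its proof uses only volume doubling and the scale-invariant Sobolev inequality on balls. Both hold for $\bar g$ and pass to uniformly equivalent metrics. The variation of the volume form contributes a term of the same size as the potential.

**Lemma 4.** *If a Ricci flow satisfies $|\mathrm{Rm}|\le2$ and $\frac12\bar g\le g\le2\bar g$ on $[t-1,t]$, then for all $k\ge0$,*
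$$\|\nabla^k\mathcal R^+(t)\|_{L_\infty}\le C_k\sup_{t-1\le s\le t}\ \sup_x\,[\mathcal R^+(s)]_{x,1}.$$

*Proof.* By (8), $(\partial_t-\Delta)|\mathcal R^+|^2\le C|\mathcal R^+|^2$. Lemma 3 with $\varrho=1/2$ bounds $\mathcal R^+$ on $[t-\frac12,t]$ by the right-hand side. On that interval the second equation of (8) is linear, and all derivatives of its coefficients are bounded by Shi's estimates. The usual Bernstein argument then bounds $\nabla^k\mathcal R^+(t)$. ∎

Neither lemma requires a lower bound on the injectivity radius. This matters for the starred types.

## 2. A priori estimates for the Ricci flow

In 2.1 and 2.2, $(M,\bar g)$ is any complete hyperkähler four-manifold with bounded curvature.

### 2.1 A heat equation for the torsion

Let $h_0=g_0-\bar g$ be small and let $P=(\bar g^{-1}g_0)^{1/2}$. Then $\omega_i(0):=\bar\omega_i(P\cdot,P\cdot)$ is a frame for $g_0$, and
$$|\omega(0)-\bar\omega|\le C|h_0|,\qquad|T(0)|\le C|\bar\nabla h_0|.\tag{9}$$
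We let it evolve along the Ricci flow by
$$D_t\omega_i=\Delta\omega_i+\frac12\sum_jN_{ij}\,\omega_j,\qquad N_{ij}=\langle\nabla\omega_i,\nabla\omega_j\rangle.\tag{10}$$
This is a semilinear heat system for sections of $\Lambda^+$. It has a local solution with bounded derivatives, which continues as long as $\mathrm{Rm}$, $\omega$ and $\nabla\omega$ stay bounded.

The matrix $G_{ij}=\langle\omega_i,\omega_j\rangle-2\delta_{ij}$ satisfies $(\partial_t-\Delta)G=\frac12(NG+GN)$ and vanishes initially. So $\omega(t)$ is a frame for $g(t)$.

**Proposition 1.** *There are two-forms $Q_i$ with $|Q|\le C|T|^2$ such that*
$$\partial_tT_i=d(-d^*T_i+Q_i).\tag{11}$$
*Moreover, for universal constants $c,C>0$,*
$$(\partial_t-\Delta)|T|^2\le-c|\mathcal R^+|^2+C|T|^4.\tag{12}$$

*Proof.* The Weitzenböck formula on two-forms reads
$$-(dd^*+d^*d)\eta=\Delta\eta-\mathrm{Ric}\circ\eta+2\mathcal R(\eta).$$
Inserting it in (10), we get
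$$\partial_t\omega_i=-(dd^*+d^*d)\omega_i-2\mathcal R(\omega_i)+\frac12\sum_jN_{ij}\omega_j.$$
By (6), $\mathcal R(\omega_i)$ is exact up to a quadratic term. Applying $d$ therefore gives (11), with
$$Q_i=\frac12\sum_jN_{ij}\omega_j\mp2A_j\wedge A_k.$$
Lemma 2 shows that $|Q|\le C|T|^2$ and $|dQ|\le C|T|(|\nabla T|+|T|^2)$.

Since $T_i$ is closed, $-dd^*T_i$ is its Hodge Laplacian. In dimension four, three-forms are dual to one-forms, so the Weitzenböck term involves only the Ricci tensor. The same is true of the time derivative of the norm. Hence
$$(\partial_t-\Delta)|T|^2\le-2|\nabla T|^2+C|\mathrm{Ric}||T|^2+C|T|^2(|\nabla T|+|T|^2).$$
By (5), (7) and Young's inequality, the right-hand side is at most $-|\nabla T|^2+C|T|^4$. A second use of (7) gives (12). ∎

### 2.2 The time-independent estimate

Let $\kappa\in(0,1]$. We say that $\bar g$ has property $(E_\kappa)$ if there are $\delta_0>0$ and $C$ such that
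$$[d\psi]_{x,1}\le CR^\kappa\big(R^{-1}\|\psi\|_{L_\infty}+\|d^+\psi\|_{L_\infty}\big)\tag{13}$$
for all smooth one-forms $\psi$, all $x\in M$, all $R\ge1$, and all metrics $g$ with $|g-\bar g|\le\delta_0$. Here $d^+$ is taken with respect to $g$.

Property $(E_1)$ always holds. Indeed, with $\eta=d\psi$ we have
$$|\eta|^2d\mu_g=2|\eta^+|^2d\mu_g-d(\psi\wedge\eta).\tag{14}$$
Multiply by the square of a cut-off function at scale $\varrho$, integrate by parts and use Young's inequality. This gives
$$[d\psi]_{x,\varrho}\le C\big(\varrho^{-1}\|\psi\|_{L_\infty}+\|d^+\psi\|_{L_\infty}\big)\qquad(\varrho>0),\tag{15}$$
and the case $\varrho=1$ implies $(E_1)$.

**Theorem 2.** *Assume $(E_\kappa)$. Let $\tau>\kappa$ and $\gamma=1+(\tau-\kappa)/2$. If $\varepsilon=\|g_0-\bar g\|_{X^\tau}$ is small enough, then (1) and (10) have a global solution with uniformly bounded curvature, and*
$$\|T(t)\|_{L_\infty}\le C\varepsilon(1+t)^{-\frac{1+\tau}2},\qquad\|\mathcal R^+(t)\|_{L_\infty}\le C\varepsilon(1+t)^{-\gamma}.$$
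*Moreover, $\|\nabla^k\mathcal R^+(t)\|_{L_\infty}\le C_k\varepsilon t^{-\gamma}$ for $t\ge1$ and all $k$. In particular, (2) holds with $X=X^\tau$.*

*Proof.* Rescaling $\bar g$ only changes the constants. By Shi's theorem, we may therefore assume that the flow exists on $[0,1]$ with $|\mathrm{Rm}|\le1$.

As $\mathcal R^+(\bar g)=0$, we have $|\mathcal R^+(0)|\le C\varepsilon$. By (8), (9), (12) and the maximum principle, the frame exists on $[0,1]$, and
$$|\mathcal R^+|+|T|\le C\varepsilon\quad\text{on }[0,1].\tag{16}$$

Fix a small $\delta>0$. Let $[0,t^*)$ be the largest interval on which the solution exists and satisfies
$$|\mathrm{Rm}|\le2,\qquad|\mathcal R^+|\le\delta(1+t)^{-\gamma},\qquad|T|\le\delta(1+t)^{-\frac{1+\tau}2}.\tag{17}$$
For $\varepsilon$ much smaller than $\delta$, (16) gives $t^*>1$. Since $\gamma>1$ and $\tau>0$, we can choose $\delta$ so that, on $[0,t^*)$,
$$|g(t)-\bar g|\le\min(\delta_0,\tfrac12),\qquad\int_0^{t^*}\big(\|\mathrm{Ric}\|_{L_\infty}+\|T\|_{L_\infty}^2\big)dt\le1.\tag{18}$$
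The constants below do not depend on $\varepsilon$ or $t^*$.

**First step: the lower order term.** Define
$$\beta_i(t)=\omega_i(0)-\bar\omega_i+\int_0^t(-d^*T_i+Q_i)\,ds.$$
By (11), $d\beta_i=T_i$.

Fix $x\in M$ and $t_1\in[1,t^*)$. Set $R=\sqrt{t_1}$, $\varphi=e^{-\operatorname{dist}(x,\cdot)/R}$ and
$$E(t)=\int\varphi^2|\beta|_g^2\,d\mu_g.$$
We integrate by parts, using $|d\varphi|\le C\varphi/R$ and $|Q|\le C|T|^2$. This yields
$$\begin{aligned}E'&\le-2\int\varphi^2|T|^2+C\big(R^{-1}+\|T\|_{L_\infty}\big)\int\varphi^2|\beta||T|+C\|\mathrm{Ric}\|_{L_\infty}E\\&\le-\int\varphi^2|T|^2+C\big(R^{-2}+\|T\|_{L_\infty}^2+\|\mathrm{Ric}\|_{L_\infty}\big)E.\end{aligned}$$
By (9) and the definition of $X^\tau$,
$$E(0)\le C\sum_{k\ge0}e^{-2k}|B(x,(k+1)R)|\,\varepsilon^2R^{-2\tau}\le C\varepsilon^2R^{-2\tau}|B(x,R)|.$$
Gronwall's lemma on $[0,R^2]$ and (18) now give
$$\int_0^{t_1}\int_{B(x,R)}|T|^2\le C\varepsilon^2R^{-2\tau}|B(x,R)|.$$

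By (12) and (17), Lemma 3 applies to $u=|T|^2$ on $[t_1/2,t_1]$. It gives $|T(x,t_1)|^2\le C\varepsilon^2R^{-2-2\tau}$. Together with (16), this proves
$$\|T(t)\|_{L_\infty}\le C\varepsilon(1+t)^{-\frac{1+\tau}2}\qquad(0\le t<t^*).\tag{19}$$

**Second step: the self-dual block.** By (8),
$$(\partial_t-\Delta)|\mathbf A|^2\le C|\mathbf A||\mathcal R^+|^2.$$
For $t_1\in[1,t^*)$, consider on $[t_1/2,t_1]$ the function
$$H=(t-t_1/2)|\mathbf A|^2+K|T|^2.$$
By (17), $t|\mathbf A|\le1$. So (12) gives, for a large universal $K$,
$$(\partial_t-\Delta)H\le(C-cK)|\mathcal R^+|^2+CK|T|^4\le CK|T|^4.$$
The maximum principle and (19) yield $t_1|\mathbf A(t_1)|^2\le C\varepsilon^2t_1^{-1-\tau}$. In view of (7) and (19),
$$\|d^+A(t)\|_{L_\infty}\le C\varepsilon t^{-1-\tau/2}\qquad(1\le t<t^*).\tag{20}$$

**Third step: the full estimate.** Apply (13) to $\psi=A_i(t)$ with $R=\sqrt t$. By (19), (20) and Lemma 2,
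$$[dA(t)]_{x,1}\le C\varepsilon\,t^{\kappa/2}\,t^{-1-\tau/2}=C\varepsilon t^{-\gamma}\qquad(1\le t<t^*).$$
The quadratic term in (7) is at most $C\varepsilon^2t^{-1-\tau}$, which is smaller. Using (16) for $t\le1$, we obtain
$$[\mathcal R^+(t)]_{x,1}\le C\varepsilon(1+t)^{-\gamma}\qquad(0\le t<t^*).$$
Lemma 4 turns this into
$$\|\nabla^k\mathcal R^+(t)\|_{L_\infty}\le C_k\varepsilon t^{-\gamma}\qquad(1\le t<t^*).\tag{21}$$

It remains to bound the full curvature. The first variation formula for the curvature tensor gives
$$\big|\partial_t|\mathrm{Rm}|\big|\le C|\nabla^2\mathrm{Ric}|+C|\mathrm{Ric}||\mathrm{Rm}|.$$
The Ricci tensor is the image of $\mathcal R^+$ under a parallel linear map. So (21) shows that the right-hand side has integral at most $C\varepsilon$ over $[1,t^*)$, and $|\mathrm{Rm}|\le1+C\varepsilon$.

For $\varepsilon$ small, this bound, (16), (19) and (21) improve all three inequalities in (17) by a fixed factor. The continuation criteria for (1) and (10) then give $t^*=\infty$. ∎

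### 2.3 The ALE case and the case of slow volume growth

With $\kappa=1$, Theorem 2 requires $\tau>1$. A nonzero tensor in $X^\tau$ can exist only if $\tau\le d/2$, so a smaller $\kappa$ is indispensable when $d\le2$.

**Proposition 2.** *Let $\bar g$ be a gravitational instanton that is not ALF, and let $\nu$ be given by Lemma 1. Then $(E_\kappa)$ holds whenever*
$$\frac{d-\nu}2<\kappa<\min\Big(1,\frac d2\Big).$$

*Proof.* Put $\eta=d\psi$ and $N=R^{-1}\|\psi\|_{L_\infty}+\|\eta^+\|_{L_\infty}$. We must show that $[\eta]_{x,1}\le CR^\kappa N$. By (15), for each fixed $c>0$,
$$[\eta]_{x,\varrho}\le C_cN\quad\text{when }\varrho\ge cR.\tag{22}$$
In particular, we may assume that $R$ is large.

**First step: balls centred at $o$.** Let $\lambda>0$ be small. Choose $s_0$ large and $\delta_0$ small, so that $g$ is within a factor $1+\lambda$ of the model metric on $\{s\ge s_0\}$. Let $D_s$ be the compact region bounded by $\Sigma_s=\{s\}\times\Sigma$, and set
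$$e(s)=\int_{D_s}|\eta|^2d\mu_g.$$

The restriction of a self-dual or anti-self-dual form to a hyperplane carries half of its squared norm. Hence
$$\big|\eta|_{\Sigma_s}\big|_g^2\le\tfrac12(|\eta^+|+|\eta^-|)^2\le\tfrac{1+\lambda}2|\eta|^2+\lambda^{-1}|\eta^+|^2.$$
Integrate (14) over $D_s$ and estimate the boundary term by (4). With the coarea formula and the bound $|D_s|+s|\Sigma_s|\le Cs^d$, we get
$$e(s)\le(1+C\lambda)\frac s\nu\,e'(s)+C_\lambda s^dN^2.$$

Let $\nu'=d-2\kappa$, which lies in $(0,\nu)$. For $\lambda$ small, the last inequality implies
$$(s^{-\nu'}e)'\ge-Cs^{d-\nu'-1}N^2.$$
Integrating, we find that for $s_0\le s\le s_1$,
$$s^{-d}e(s)\le C(s_1/s)^{2\kappa}\big(s_1^{-d}e(s_1)+N^2\big).\tag{23}$$
Now $B(o,s/C)\subset D_s\subset B(o,Cs)$. Taking $s_1\approx R$ and using (22), we conclude that
$$[\eta]_{o,\varrho}\le C(R/\varrho)^\kappa N\qquad(1\le\varrho\le R).\tag{24}$$

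**Second step: balls far from $o$.** By (3), there is $c_0\in(0,\frac12)$ with the following property. On the ball $\tilde B(c_0r(x))\subset T_xM$, the map $\exp_x$ is an immersion and $\exp_x^*\bar g$ is within a factor $1+\lambda$ of the flat metric.

Let $m(\varrho)$ be the quadratic mean of $\exp_x^*\eta$ over $\tilde B(\varrho)$. The proof of (23) applies to the Euclidean balls $\tilde B(\varrho)$, for which $d=\nu=4$. After reducing $\lambda$, and with it $c_0$ and $\delta_0$, we obtain
$$m(3)\le C\varrho^\kappa\big(m(\varrho)+N\big)\qquad(3\le\varrho\le c_0r(x)).\tag{25}$$

We next compare $m$ with averages on $M$. Suppose that $3\varrho\le c_0r(x)$, and let $n(y,\varrho)$ be the number of preimages of $y$ in $\tilde B(\varrho)$. Any two points $y,y'\in B(x,\varrho)$ are joined by a path of length less than $2\varrho$. Lifting this path shows that $n(y,\varrho)\le n(y',3\varrho)$. Integrating in $y'$, or in $y$, gives
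$$n(y,\varrho)\le\frac{C\varrho^4}{|B(x,\varrho)|},\qquad n(y',3\varrho)\ge\frac{c\varrho^4}{|B(x,\varrho)|}.$$
Therefore
$$m(\varrho)\le C[\eta]_{x,\varrho},\qquad[\eta]_{x,\varrho}\le Cm(3\varrho).\tag{26}$$

**Third step: conclusion.** If $r(x)\le9/c_0$, then $[\eta]_{x,1}\le C[\eta]_{o,9/c_0}$, and (24) gives the result.

Otherwise, set $\varrho=\frac13\min(c_0r(x),R)$, so that $\varrho\ge3$. By (25) and (26),
$$[\eta]_{x,1}\le C\varrho^\kappa\big([\eta]_{x,\varrho}+N\big).$$
It suffices to check that $[\eta]_{x,\varrho}\le C(R/\varrho)^\kappa N$. If $2r(x)\ge R$, then $\varrho\ge c_0R/6$, and this follows from (22). If $2r(x)<R$, then $\varrho=c_0r(x)/3$. In that case $[\eta]_{x,\varrho}\le C[\eta]_{o,2r(x)}$ by volume doubling, and (24) applies. ∎

## 3. Applications

We first prove the stability theorem.

*Proof of Theorem 1.* Set $\tau_*=1$ in the ALF case and $\tau_*=(d-\nu)/2$ otherwise. Then $\tau_*<d/2$, and $\tau_*=0$ in the ALE case. Given $\tau>\tau_*$, property $(E_\kappa)$ holds for some $\kappa<\tau$. This follows from (15) in the ALF case and from Proposition 2 in the others.

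Theorem 2 and (5) give global existence and the decay of the Ricci tensor. They also give
$$\int_1^\infty\|\nabla^k\mathrm{Ric}\|_{L_\infty}\,dt<\infty\qquad\text{for every }k.$$
Integrating (1) in time, we see that $g(t)$ converges in $C^k(M)$, for every $k$, to a metric $g_\infty$. The rate in $L_\infty$ is the stated one. In particular $|g_\infty-\bar g|\le C\varepsilon$, so $g_\infty$ is complete and has the same volume growth as $\bar g$.

The frames $\omega(t)$ are bounded in $C^1$, and $\nabla\omega(t)\to0$ uniformly. A subsequence therefore converges locally uniformly to a parallel frame for $g_\infty$. So $g_\infty$ is hyperkähler. It is not flat if $\varepsilon$ is small. Indeed, by (8) and Shi's estimates, or simply by continuous dependence on the data, $g(1)$ has curvature bounded away from zero at some point, and the last step of the proof of Theorem 2 shows that $|\mathrm{Rm}|$ then changes by at most $C\varepsilon$.

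It remains to show that its curvature is square integrable. If $d=4$, this follows from the theorem of Cheeger and Naber [2] that Ricci-flat four-manifolds with Euclidean volume growth are ALE.

Let $d<4$. By (3), for a small fixed $c>0$, the metric $\exp_x^*g_\infty$ on $\tilde B(cr(x))$ is Ricci-flat and uniformly close to the flat metric; here $\exp_x$ is that of $\bar g$. Anderson's regularity theorem for Einstein metrics with almost Euclidean volume ratios [1] gives $|\mathrm{Rm}(g_\infty)|\le Cr^{-2}$. This bound is square integrable because $d<4$. ∎

The norm of $X^\tau$ is controlled by more familiar ones.

**Corollary.** *The conclusions of Theorem 1 hold in each of the following situations, with $\varepsilon$ replaced by the norm indicated.*

1. *$\bar g$ is any gravitational instanton, $\tau>\tau_*$, and $\|h_0\|_{C^2}+\|r^\tau h_0\|_{L_\infty}$ is small.*
2. *$\|h_0\|_{C^2}+\|h_0\|_{L_p}$ is small, where $1\le p<\infty$ in the ALE case, $1\le p<3$ in the ALF case, and $1\le p\le2$ in the ALG and ALH cases.*

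*Proof.* For the first case we may decrease $\tau$ and assume that $\tau<d/2$. If $r(x)\ge2R$, then $r^{-\tau}\le R^{-\tau}$ on $B(x,R)$. Otherwise,
$$[r^{-\tau}]_{x,R}^2\le CR^{-d}\int_{B(o,3R)}r^{-2\tau}\le CR^{-2\tau}.$$

For the second case we may assume that $p\ge2$, by interpolation with $L_\infty$. Hölder's inequality and the uniform volume growth give
$$[h_0]_{x,R}\le CR^{-d/p}\|h_0\|_{L_p}.$$
In each of the listed ranges, $d/p>\tau_*$. ∎

**Remark 1.** Smallness in $C^2$ can be relaxed to smallness in $L_\infty$ if one starts with a short stretch of Ricci–DeTurck flow relative to $\bar g$. By Simon [19], that flow exists on a fixed interval $[0,t_0]$, and $h=g-\bar g$ satisfies $|\bar\nabla^kh|\le C_kt^{-k/2}$ and
$$\partial_t|h|^2\le g^{ab}\bar\nabla_a\bar\nabla_b|h|^2-|\bar\nabla h|^2+C|h|^2.$$
The maximum principle bounds $\|h(t_0)\|_{L_\infty}$ by $C\|h_0\|_{L_\infty}$. Integrating against the weights $\varphi^2$ of Section 2.2 propagates the bound on $R^\tau[h]_{x,R}$. By interpolation, $h(t_0)$ is small in $C^2$, so Theorem 1 applies to $g(t_0)$. For hyperkähler ALE four-manifolds, this extends the range $p<4$ of [17] to all finite $p$.

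**Remark 2.** The limit $g_\infty$ is not claimed to be isometric to $\bar g$, since gravitational instantons come in families. Nor do we claim that the values of $\tau_*$ are optimal. In particular, ALF perturbations that decay like $r^{-1}$ or more slowly are not covered. On the other hand, Theorem 2 with $\kappa=1$ uses no information about the end of $M$. It gives (2), for $\tau>1$, near every complete hyperkähler four-manifold with bounded curvature.

## References

1. M. Anderson, Convergence and rigidity of manifolds under Ricci curvature bounds, *Invent. Math.* 102 (1990).
2. J. Cheeger, A. Naber, Regularity of Einstein manifolds and the codimension 4 conjecture, *Ann. of Math.* 182 (2015).
3. J. Cheeger, G. Tian, Curvature and injectivity radius estimates for Einstein 4-manifolds, *J. Amer. Math. Soc.* 19 (2006).
4. B.-L. Chen, X.-P. Zhu, Uniqueness of the Ricci flow on complete noncompact manifolds, *J. Differential Geom.* 74 (2006).
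5. G. Chen, J. Viaclovsky, Gravitational instantons with quadratic volume growth, *J. London Math. Soc.* 109 (2024).
6. R. Danchin, P. B. Mucha, New maximal regularity results for the heat equation in exterior domains, and applications, arXiv preprint (2012).
7. A. Deruelle, K. Kröncke, Stability of ALE Ricci-flat manifolds under Ricci flow, *J. Geom. Anal.* 31 (2021).
8. F. Di Giovanni, Convergence of Ricci flow solutions to Taub-NUT, *Comm. Partial Differential Equations* 46 (2021).
9. S. Donaldson, P. Kronheimer, *The Geometry of Four-Manifolds*, Oxford University Press, 1990.
10. D. Fadel, E. Loubeau, A. Moreno, H. Sá Earp, Flows of geometric structures, *J. Reine Angew. Math.* 817 (2024).
11. U. Fowdar, H. Sá Earp, Flows of SU(2)-structures, preprint (2024).
12. R. Haslhofer, R. Müller, Dynamical stability and instability of Ricci-flat metrics, *Math. Ann.* 360 (2014).
13. N. Hitchin, The self-duality equations on a Riemann surface, *Proc. London Math. Soc.* 55 (1987).
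14. G. Holzegel, T. Schmelzer, C. Warnick, Ricci flows connecting Taub–NUT and Taub–Bolt metrics, *Class. Quantum Grav.* 24 (2007).
15. D. Kim, T. Ozuch, Ricci flow on ALF manifolds, preprint (2025).
16. H. Koch, T. Lamm, Geometric flows with rough initial data, *Asian J. Math.* 16 (2012).
17. K. Kröncke, O. L. Petersen, Convergence of the Ricci flow to Ricci-flat ALE manifolds and positive scalar curvature rigidity, preprint (2020).
18. S. Sun, R. Zhang, Collapsing geometry of hyperkähler 4-manifolds and applications, *Acta Math.* 233 (2024).
19. M. Simon, Deformation of $C^0$ Riemannian metrics in the direction of their Ricci curvature, *Comm. Anal. Geom.* 10 (2002).
20. L. Saloff-Coste, Uniformly elliptic operators on Riemannian manifolds, *J. Differential Geom.* 36 (1992).
21. O. Schnürer, F. Schulze, M. Simon, Stability of Euclidean space under Ricci flow, *Comm. Anal. Geom.* 16 (2008).
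22. N. Šešum, Linear and dynamical stability of Ricci-flat metrics, *Duke Math. J.* 133 (2006).
23. W.-X. Shi, Deforming the metric on complete Riemannian manifolds, *J. Differential Geom.* 30 (1989).
24. M. Stolarski, A. Waldron, Integrable deformations and stability of the Ricci flow, preprint.
25. J. Fine, C. Yao, Hypersymplectic 4-manifolds, the $G_2$-Laplacian flow, and extension assuming bounded scalar curvature, *Duke Math. J.* 167 (2018).
26. R. Hamilton, Four-manifolds with positive curvature operator, *J. Differential Geom.* 24 (1986).
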